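\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\ts{\widetilde{S}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[First integrals and invariant foliations]{Meromorphic first integrals and invariant foliations of cohomologically hyperbolic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a dominant rational self-map of a complex projective manifold, one of whose dynamical degrees exceeds all the others. We study $f$-invariant analytic objects on a Zariski open subset, with no assumption on their growth at the boundary. We prove that (1) every meromorphic first integral is constant; (2) every invariant analytic hypersurface and every invariant holomorphic foliation is algebraic; and (3) every meromorphic solution of a linear difference equation along $f$ with rational coefficients is rational. These results come from a growth estimate for closed positive currents. The same estimate gives a sharp bound for the growth of meromorphic semiconjugacies.
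\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $N\geq1$, with an ample divisor $D$. The dynamical degrees of a dominant rational map $f\colon X\dashrightarrow X$ are the numbers
\[
\delta_k=\delta_k(f):=\lim_{m\to\infty}\deg_k(f^m)^{1/m},\qquad \deg_k(f^m):=\big((f^m)^*(D^k)\cdot D^{N-k}\big),
\]
for $0\leq k\leq N$; see \cite{DS05}. A \emph{first integral} of $f$ is a function $h$ with $h\circ f=h$. By the product formula \cite{DN11}, a non-constant rational first integral forces two consecutive dynamical degrees to be equal. Facts of this kind underlie the use of degree growth as a test for integrability (cf.\ \cite{Be99}).

The phase space of interest, however, is often a Zariski open subset $U\subset X$, such as $\CC^N$, and a first integral on $U$ may have essential singularities along $X\setminus U$. For instance, $x\mapsto x+1$ preserves $e^{2\pi ix}$, although it preserves no non-constant rational function. We show that the dynamical degrees govern these transcendental invariants too. If no two consecutive dynamical degrees are equal, then on every non-empty Zariski open subset
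\begin{itemize}
\item each meromorphic first integral of $f$ is constant;
\item each $f$-invariant holomorphic foliation is algebraic.
\end{itemize}

\subsection{Cohomologically hyperbolic maps}
Put $\mu_k=\delta_k/\delta_{k-1}$ for $1\leq k\leq N$, and $\mu_{N+1}=0$. We have $\mu_1\geq1$, and $\mu_1\geq\dots\geq\mu_N$ by the Khovanskii--Teissier inequalities.

\begin{definition}[cf.\ \cite{Gu10}]
Let $1\leq p\leq N$. The map $f$ is \emph{$p$-cohomologically hyperbolic} if $\mu_p>1>\mu_{p+1}$. We drop $p$ from the name when its value does not matter.
\end{definition}

Examples include birational maps of surfaces with $\delta_1>1$, birational maps of threefolds with $\delta_1\neq\delta_2$, polarized endomorphisms, and the regular polynomial automorphisms of $\CC^N$ in the sense of Sibony \cite{Si99}.

\subsection{The algebraicity problem}
The following question puts several problems that have been studied separately into a common form.

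\begin{question}\label{ques}
Let $f$ be cohomologically hyperbolic and $U\subset X$ a non-empty Zariski open subset. Are the following objects on $U$ necessarily algebraic?

\smallskip
$(\mathrm a)$ Meromorphic first integrals and invariant analytic hypersurfaces.

\smallskip
$(\mathrm b)$ Invariant singular holomorphic foliations.

\smallskip
$(\mathrm c)$ Meromorphic solutions of $\Phi\circ f=A\Phi$, where $A\in\mathrm{GL}_k(\CC(X))$.
\end{question}

The closest earlier result concerns polynomial automorphisms of $\CC^2$ with $\delta_1>1$. Brunella \cite{Br99} showed that they preserve no algebraic foliation, and Cantat and Dujardin \cite[Section 4]{CD24b} extended this to all holomorphic foliations of $\CC^2$. Their proof uses stable manifolds and the rigidity of the Green currents of H\'enon maps. For birational maps of surfaces, invariant \emph{algebraic} foliations were classified by Cantat and Favre \cite{CF03}.

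For $f(z)=z^q$ and $U=\CC$, part (c) is a theorem of Rand\'e on Mahler functions \cite{Ra92,BCR13}. As for (a), Casale and Roques \cite{CR08} gave Galois-theoretic obstructions to rational integrability, and transcendental covariant curves of birational maps are discussed in \cite{BHM09}. Analytic first integrals of a particular map can sometimes be excluded using repelling cycles or homoclinic points. For certain H\'enon maps and monomial maps, the absence of holomorphic invariants also appears in work of Demailly \cite{De78} and Zaffran \cite{Za08} on the Serre problem. We know of no earlier result on Question \ref{ques} that covers all birational surface maps with $\delta_1>1$, or that assumes only a condition on the dynamical degrees in higher dimension.

\subsection{Main theorems}
We answer all parts of Question \ref{ques} affirmatively. In the statements below, $f\colon X\dashrightarrow X$ is $p$-cohomologically hyperbolic and $U\subset X$ is any non-empty Zariski open subset. We do not assume that $U$ is invariant.

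We begin with an extension theorem. Masses are measured with a K\"ahler form on $X$.

\begin{mainthm}\label{thm_current}
Let $S$ be a closed positive $(1,1)$-current on $U$ such that $f^*S=\theta S$, where $\mu_{p+1}<\theta<\mu_p$. Then $S$ has finite mass, and so it extends to a closed positive current on $X$. In particular, this holds when $f^*S=S$.
\end{mainthm}

Neither endpoint of the interval can be moved outwards, and hyperbolicity cannot be dropped; see Example \ref{ex_mon}. The next theorem treats linear equations.

\begin{mainthm}\label{thm_linear}
Let $A\in\mathrm{GL}_k(\CC(X))$ and $B\in\CC(X)^k$.

\smallskip
$(1)$ Every vector $\Phi$ of meromorphic functions on $U$ with $\Phi\circ f=A\Phi+B$ is rational.

\smallskip
$(2)$ Every meromorphic map $\Phi$ from $U$ to a Grassmannian of subspaces of $\CC^k$ with $\Phi\circ f=A\Phi$ is rational.
\end{mainthm}

Thus invariant meromorphic vector fields, differential forms and affine connections are rational. We also obtain the following.

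\begin{mainthm}\label{thm_geom}
$(1)$ Every meromorphic function $h$ on $U$ with $h\circ f=h$ is constant.

\smallskip
$(2)$ Every closed analytic hypersurface $\Gamma\subset U$ with $f^{-1}(\Gamma)=\Gamma$ is algebraic.

\smallskip
$(3)$ Every $f$-invariant singular holomorphic foliation or distribution on $U$, of any rank, is the restriction of an algebraic one on $X$.
\end{mainthm}

\begin{corollary}
If a birational self-map of a projective surface has a non-constant meromorphic first integral on some non-empty Zariski open subset, then its algebraic entropy $\log\delta_1$ is zero.
\end{corollary}

\begin{remark}
Theorem \ref{thm_geom}(3) and Brunella's theorem recover the result of Cantat and Dujardin quoted above. More generally, for birational surface maps with $\delta_1>1$, the classification in \cite{CF03} now applies to holomorphic foliations on Zariski open subsets.
\end{remark}

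Non-linear equations can have transcendental solutions, but these must grow slowly. We measure growth by the characteristic function $T_\Phi$ of Section \ref{sec_char}, for which $U$ is taken to be the complement of a reduced ample divisor. When $U=\CC^N$, the variable $r$ is essentially the \emph{logarithm} of the radius.

\begin{mainthm}\label{thm_semi}
Let $g\colon Y\dashrightarrow Y$ be a dominant rational self-map of a projective manifold, which is birational if $p<N$. Let $\Phi\colon U\dashrightarrow Y$ be a meromorphic map with Zariski dense image such that $\Phi\circ f=g\circ\Phi$. Put
\[
\kappa=\max\left\{\frac{\log\delta_1(g)}{\log\mu_p},\ \frac{\log\delta_1(g^{-1})}{\log(1/\mu_{p+1})}\right\},
\]
omitting the second term if $p=N$. Then either $\Phi$ is rational, or $T_\Phi(r)=O(r^{\kappa+\eps})$ for every $\eps>0$.
\end{mainthm}

The exponent is attained in Example \ref{ex_tate}. Theorem \ref{thm_semi} shows that a holomorphic conjugacy between cohomologically hyperbolic polynomial automorphisms of $\CC^N$ has order zero. For $N=2$ such a conjugacy is polynomial \cite{CD24a}; we do not decide whether this holds for $N\geq3$.

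The proofs encode the growth of a current in a divisor $Z$ supported on the boundary. Stokes' formula shows that $Z$ has a weak form of nefness. The Hodge index theorem then bounds the degree of $Z$ at time $m$ by its degrees at times $0$ and $2m$. The technique of comparing three iterates on a common model was used by Matsuzawa and Wang \cite[Section 3]{MW24} to bound heights, and was developed by Xie \cite{Xi24}. Their inequalities apply to points and curves, and Proposition \ref{prop_three} is a version for divisors.

\subsection*{Organization of the paper}
Section \ref{sec_prel} introduces the models and the characteristic functions. Section \ref{sec_aux} contains the intersection inequality and the estimates for currents. Theorems \ref{thm_current}, \ref{thm_linear} and \ref{thm_geom} are proved in Section \ref{sec_proof}, which ends with examples. Section \ref{sec_semi} deals with Theorem \ref{thm_semi}.

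\subsection*{Convention}
\begin{itemize}
\item An identity involving $f$, such as $f^*S=\theta S$, is only required to hold on some non-empty Zariski open subset on which $f$ is \'etale and both sides are defined.
\item We normalize $dd^c\log|s|=[s=0]$. For a reduced divisor $F=\sum F_j$ on a projective manifold, we fix functions $\lambda_j=-\log\|s_j\|\geq0$, where $s_j$ is the canonical section of $\mathcal O(F_j)$ and the metric is smooth. For $Z=\sum z_jF_j$ we put $\lambda_Z=\sum z_j\lambda_j$. Off $F$, the form $dd^c\lambda_Z$ coincides with a smooth form in the class of $Z$.
\item A real $(N-1,N-1)$-form $\Theta$ is called positive or negative definite at a point if the Hermitian form $\xi\mapsto i\xi\wedge\bar\xi\wedge\Theta$ on $(1,0)$-covectors is so.
\item When $N=1$, statements involving a product of $N-2$ factors are empty, and the steps that use them are to be skipped.
\end{itemize}

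\section{Preliminaries}\label{sec_prel}

We use two standard facts from \cite[Chapter III, Section 2]{De12}. By the Skoda--El Mir theorem, a closed positive current of locally finite mass near an analytic set extends by zero to a closed current across that set. By the support theorem, a closed positive $(1,1)$-current carried by a proper analytic subset is a non-negative combination of its components of codimension one.

It follows that a closed positive $(1,1)$-current on $U$ gives finite mass to each proper algebraic subset. We may therefore shrink $U$, and we assume from now on that $U=X\setminus D$, with $D=\sum D_k$ reduced and ample. Choose a positively curved metric on $\mathcal O(D)$ such that $\tau:=-\log\|s_D\|\geq0$, and let $\omega$ be its K\"ahler form. Thus $dd^c\tau=\omega$ on $U$.

\subsection{Models}\label{sec_model}
Let $m\geq1$. Choose a non-empty Zariski open subset $V\subset U$ such that $f^m$ is an \'etale morphism with values in $U$, both on $V$ and on $f^m(V)$. By resolution of singularities, $V$ has a smooth projective compactification $W=W_m$ with the following properties.
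\begin{itemize}
\item The complement $E=\sum_jE_j$ of $V$ is a simple normal crossing divisor.
\item For $i=0,1,2$, the map $f^{im}|_V$ extends to a morphism $\pi_i\colon W\to X$. We write $H_i=\pi_i^*D=\sum_jh_{ij}E_j$.
\item The ideal $\mathcal O(-H_0)+\mathcal O(-H_2)$ is invertible.
\end{itemize}
Put $\tau_i=\tau\circ\pi_i$ and $\omega_i=\pi_i^*\omega$. Then $\tau_i=\lambda_{H_i}+O(1)$ and $(H_i^N)=\deg(\pi_i)(D^N)$. The last property gives
\begin{equation}\label{eq_min}
\lambda_{\min(H_0,H_2)}=\min(\lambda_{H_0},\lambda_{H_2})+O(1),
\end{equation}
where the minimum of divisors is taken coefficientwise. For an effective $\RR$-divisor $Z=\sum z_jE_j$, set
\[
b_i(Z)=\frac{(Z\cdot H_i^{N-1})}{(H_i^N)}\qquad(i=0,1,2).
\]

\begin{lemma}\label{lem_select}
For each component $D_k$ of $D$ there is an index $j=j(k)$ such that
\[
\pi_1(E_j)=D_k\quad\text{and}\quad z_j\leq(D^N)\,b_1(Z)\,h_{1j}.
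\]
Moreover, there is a closed algebraic subset $\Sigma\subset D$, of codimension at least two in $X$, with the following property. Every point of $D_k\setminus\Sigma$ has a preimage in $E_{j}$ near which $\pi_1$ is a map of polydiscs
\[
\Delta'\to\Delta,\qquad (t,y)\mapsto(t^{h_{1j}},y),
\]
where $E\cap\Delta'$ and $D\cap\Delta$ are given by the vanishing of the first coordinate.
\end{lemma}

\begin{proof}
Let $G$ be the part of $H_1$ formed by the components mapping onto $D_k$. Then $\pi_{1*}G=\deg(\pi_1)D_k$, so $(G\cdot H_1^{N-1})\geq\deg(\pi_1)$. Among these components choose $E_j$ with $z_j/h_{1j}$ minimal. Intersecting $Z\geq(z_j/h_{1j})G$ with $H_1^{N-1}$ gives the inequality.

The local form holds at every point of $E_j$ which lies on no other component of $E$, maps to a smooth point of $D$, and is an \'etale point of $E_j\to D_k$. The remaining points form a proper closed subset of $E_j$. Let $\Sigma$ be the union of the images of these subsets.
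\end{proof}

\subsection{Characteristic functions}\label{sec_char}
Let $S$ be a closed positive $(1,1)$-current on $U$. For $m\geq0$ put
\begin{align*}
M_m(r)&=\int_{\{\tau<r\}}(f^m)^*S\wedge\omega^{N-1},\\
M_{-m}(r)&=\delta_N^{-m}\int_{\{\tau\circ f^m<r\}}S\wedge(f^m)^*\omega^{N-1}.
\end{align*}
The integrals are taken within a non-empty Zariski open subset of $U$ on which $f^m$ is \'etale with values in $U$; for $m=0$ we take $U$ itself. They may be infinite when $m\neq0$. Another choice of this subset changes them by $O(1)$. We set
\[
T_k(r)=\int_0^rM_k(t)\,dt\quad(k\in\ZZ),\qquad M=M_0,\qquad T=T_0.
\]
Thus $T(r)=\int(r-\tau)^+S\wedge\omega^{N-1}$. Since
\begin{equation}\label{eq_MT}
T_k(r)\leq rM_k(r)\leq T_k(2r),
\end{equation}
we have $T(r)=O(r)$ if $S$ has finite mass, and $T(r)/r\to\infty$ otherwise.

On $V\subset W_m$ we consider the current $\ts=\pi_1^*S$. A change of variables gives
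\begin{equation}\label{eq_change}
\int_{V\cap\{\tau_i<r\}}\ts\wedge\omega_i^{N-1}=\deg(\pi_i)\,M_{(1-i)m}(r)+O(1)\qquad(i=0,1,2).
\end{equation}

A meromorphic map $\Phi\colon U\dashrightarrow\PP^k$ is locally given by a holomorphic vector $\varphi$ whose entries have no common factor. We put $S_\Phi=dd^c\log\|\varphi\|$, and write $T_\Phi$ for the function $T$ of this current. Let $v_l$ be the $l$-th Veronese map, normalized by $\|v_l(y)\|=\|y\|^l$. The next lemma is a form of the First Main Theorem of Nevanlinna theory.

\begin{lemma}\label{lem_fmt}
Let $S=S_\Phi$, and let $R$ be a vector of homogeneous polynomials of degree $le$ with coefficients in $\CC(X)$.

\smallskip
$(1)$ If $v_l\circ\Phi\circ f^m=[R(\Phi)]$, then $T_m(r)\leq e\,T(2r)+O(r)$.

\smallskip
$(2)$ If $v_l\circ\Phi=[R(\Phi\circ f^m)]$, then $T_{-m}(r)\leq e\,T(2r)+O(r)$.

\smallskip
$(3)$ If $S$ has finite mass, then $\Phi$ is rational.
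\end{lemma}

\begin{proof}
Let $\sigma\geq0$ be a smooth $(N,N)$-form of total mass $(D^N)$ with compact support in $U$. Solve $(\omega+dd^ch)\wedge\omega^{N-1}=\sigma$ on $X$ with $h\leq0$ smooth, and put $\tau'=\tau+h$. For large $r$,
\[
(r-\tau)^+\leq(r-\tau')^+\leq(2r-\tau)^+.
\]
If $\chi$ is smooth and convex with $-1\leq\chi'\leq0$, then $dd^c\chi(\tau')\wedge\omega^{N-1}\geq-\sigma$. Let $\pi$ be $\mathrm{id}_X$ or $\pi_1$, and let $w\leq0$ be a function on $\pi^{-1}(U)$ which is locally a difference of plurisubharmonic functions. Integrating by parts and letting $\chi$ tend to $(r-\cdot)^+$, we get
\begin{equation}\label{eq_jensen}
\int(r-\tau'\circ\pi)^+\,dd^cw\wedge\pi^*\omega^{N-1}\leq\int|w|\,\pi^*\sigma=O(1).
\end{equation}

Take $\pi=\mathrm{id}_X$ for (1) and $\pi=\pi_1$ for (2). The map $\Psi=[R(\Phi\circ\pi)]$ is meromorphic on all of $\pi^{-1}(U)$. After clearing denominators, the coefficients of $R$ are global sections of a line bundle on the source of $\pi$. Give it a smooth metric, with curvature $\alpha$, scaled so that
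\[
w:=\log\|R(\varphi\circ\pi)\|-le\log\|\varphi\circ\pi\|\leq0.
\]
Then $dd^cw\geq S_\Psi-le\,\pi^*S-\alpha$, and (\ref{eq_jensen}) gives
\[
\int(r-\tau\circ\pi)^+S_\Psi\wedge\pi^*\omega^{N-1}\leq le\deg(\pi)\,T(2r)+O(r).
\]
On $V$ we have $S_\Psi=l\,(f^m)^*S$ in case (1), and $S_\Psi=lS$ in case (2). Both claims follow.

For (3), apply (\ref{eq_jensen}) to $w=\log(|\ell(\varphi)|/\|\varphi\|)$, where $\ell$ is a linear form of norm one with $\ell(\varphi)\not\equiv0$. It shows that the divisor of $\ell(\varphi)$ has finite mass. This divisor is then algebraic, by the theorems of Bishop \cite{Bi64} and Chow. Hence a non-constant ratio of two coordinates of $\Phi$ is holomorphic and omits $0$ and $1$ on a non-empty Zariski open subset. It is rational by the big Picard theorem in several variables \cite{Bo72}.
\end{proof}

\section{Auxiliary results}\label{sec_aux}

\subsection{An inequality for divisors}
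We work on the model $W=W_m$.

\begin{definition}
An effective $\RR$-divisor $Z=\sum z_jE_j$ is \emph{weakly nef} if $(Z\cdot E_j\cdot\beta)\geq0$ for every $j$ and every product $\beta$ of $N-2$ ample divisors.
\end{definition}

The inequality for a given $j$ is automatic when $z_j=0$.

\begin{lemma}\label{lem_ptolemy}
Let $\beta$ be a product of $N-2$ nef divisors, and write $q(A,B)=(A\cdot B\cdot\beta)$. If each of $A_1,\dots,A_4$ is nef or weakly nef, then
\begin{equation}\label{eq_ptolemy}
q(A_1,A_2)q(A_3,A_4)\leq2q(A_1,A_3)q(A_2,A_4)+2q(A_1,A_4)q(A_2,A_3).
\end{equation}
In particular,
\begin{equation}\label{eq_reverse}
q(A_1,A_2)q(A_3,A_3)\leq4q(A_1,A_3)q(A_2,A_3).
\end{equation}
\end{lemma}

\begin{proof}
By continuity and homogeneity, we may assume that $\beta$ is the class of a smooth surface cut out by very ample divisors. On this surface each $A_i$ has non-negative square and non-negative degree. By the Hodge index theorem, it lies in the closed positive cone of a Lorentzian space, which we may enlarge to have dimension at least two.

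Both sides of (\ref{eq_ptolemy}) are linear in each $A_i$. So it suffices to treat isotropic vectors $A_i=(1,x_i)$, where $x_i$ is a Euclidean unit vector. Then $q(A_i,A_j)=|x_i-x_j|^2/2$, and (\ref{eq_ptolemy}) follows by squaring Ptolemy's inequality.
\end{proof}

\begin{proposition}\label{prop_three}
There are numbers $\gamma_m\geq1$, depending only on $X,f,D$ and $m$, such that $\gamma_m^{1/m}\to1$ and every weakly nef divisor $Z$ on $W_m$ satisfies
\[
b_1(Z)\leq\gamma_m\big(\mu_p^{-m}\,b_0(Z)+\mu_{p+1}^m\,b_2(Z)\big).
\]
\end{proposition}

\begin{proof}
Put
\[
I_{a,c}=(H_2^a\cdot H_1^{N-a-c}\cdot H_0^c),\qquad J_{a,c}=(Z\cdot H_2^a\cdot H_1^{N-1-a-c}\cdot H_0^c).
\]
The numbers $I_{a,c}$ are positive and do not depend on the choice of $W_m$. All the terms $o(m)$ below are independent of $Z$.

We first show that
\begin{equation}\label{eq_mixed}
I_{a,c}=(\delta_a\delta_{N-c})^me^{o(m)};
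\end{equation}
such mixed degrees are studied in general in \cite{Xi24}. Let $\ell_{a,c}=\log I_{a,c}-m\log(\delta_a\delta_{N-c})$. Since
\[
I_{a,0}=\delta_N^m\deg_a(f^m),\quad I_{0,c}=\deg_{N-c}(f^m),\quad I_{a,N-a}=\deg_a(f^{2m}),
\]
we have $\ell_{a,c}=o(m)$ when $a=0$, $c=0$ or $a+c=N$. For $a+c\leq N-2$, let $\beta_{a,c}=H_2^aH_1^{N-2-a-c}H_0^c$. Applying (\ref{eq_reverse}) to $\beta_{a,c}$ and $(H_2,H_0,H_1)$ gives
\[
\ell_{a+1,c+1}+\ell_{a,c}-\ell_{a+1,c}-\ell_{a,c+1}\leq\log4.
\]
Summing over the unit squares of $[0,a]\times[0,c]$ gives $\ell_{a,c}\leq o(m)$. Summing over those of $[0,a]\times[c,N-a]$ gives $-\ell_{a,c}\leq o(m)$. This proves (\ref{eq_mixed}).

Now put $x_{a,c}=J_{a,c}/I_{a,c}$. Applying (\ref{eq_ptolemy}) to $\beta_{a,c}$ and $(Z,H_1,H_2,H_0)$ gives
\[
x_{a,c}\leq2\,\frac{I_{a+1,c}I_{a,c+1}}{I_{a,c}I_{a+1,c+1}}\,(x_{a+1,c}+x_{a,c+1})=e^{o(m)}(x_{a+1,c}+x_{a,c+1}).
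\]
Consequently
\begin{equation}\label{eq_edge}
b_1(Z)=x_{0,0}\leq e^{o(m)}\sum_{a=0}^{N-1}x_{a,N-1-a}.
\end{equation}

Finally, write $J_a=J_{a,N-1-a}$ and $I_a=I_{a,N-a}$. Apply (\ref{eq_reverse}) to $\beta=H_2^aH_0^{N-2-a}$ and the triples $(Z,H_2,H_0)$ and $(Z,H_0,H_2)$. We obtain
\[
\frac{J_{a+1}}{I_{a+1}}\leq4\,\frac{J_a}{I_a},\qquad\frac{J_a}{I_{a+1}}\leq4\,\frac{J_{a+1}}{I_{a+2}}\qquad(0\leq a\leq N-2).
\]
As $J_0/I_0=b_0(Z)$ and $J_{N-1}/I_N=b_2(Z)$, it follows that
\[
J_a\leq4^N\min\{I_a\,b_0(Z),\ I_{a+1}\,b_2(Z)\}\qquad(0\leq a\leq N-1).
\]
Dividing by $I_{a,N-1-a}$ and using (\ref{eq_mixed}), we get
\[
x_{a,N-1-a}\leq e^{o(m)}\min\{\mu_{a+1}^{-m}\,b_0(Z),\ \mu_{a+1}^m\,b_2(Z)\}.
\]
In (\ref{eq_edge}), use the first bound when $a<p$ and the second when $a\geq p$.
\end{proof}

\subsection{Mass estimates}
In this subsection and the next, $(X',\eta)$ is a projective manifold of dimension $N$ with a K\"ahler form, $F=\sum F_j$ is a reduced divisor, and $S'$ is a closed positive $(1,1)$-current on $X'\setminus F$. For $\Omega\subset X'\setminus F$ we write $\|S'\|_\Omega=\int_\Omega S'\wedge\eta^{N-1}$. The first lemma is in the spirit of Oka's inequality for currents \cite{FS95}.

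\begin{lemma}\label{lem_flux}
Let $\psi$ be a smooth exhaustion of $X'\setminus F$, and $\beta$ a product of $N-2$ smooth closed semipositive $(1,1)$-forms on $X'$.

\smallskip
$(1)$ For every $r$ we have $\int_{\{\psi<r\}}S'\wedge\beta\wedge dd^c\psi\geq0$.

\smallskip
$(2)$ Suppose that $dd^c\psi$ extends smoothly to $X'$, and that $dd^c\psi\wedge\beta$ is negative definite along a closed set $K\subset X'$. Then there are an open set $\mathcal U\supset K$ and a constant $C$ such that, for every $r$,
\[
\|S'\|_{\{\psi<r\}}\leq C\|S'\|_{\{\psi<r\}\setminus\mathcal U}.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, non-increasing, and zero near $+\infty$. By Stokes' formula,
\begin{equation}\label{eq_stokes}
\int\chi(\psi)\,S'\wedge\beta\wedge dd^c\psi=-\int\chi'(\psi)\,S'\wedge\beta\wedge d\psi\wedge d^c\psi\geq0.
\end{equation}
Letting $\chi$ increase to the indicator function of $(-\infty,r)$ proves (1). In (2), the form $dd^c\psi\wedge\beta$ is at most $-c\,\eta^{N-1}$ on a neighbourhood $\mathcal U$ of $K$, for some $c>0$, and at most $C'\eta^{N-1}$ everywhere. Insert these bounds in (1).
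\end{proof}

\begin{lemma}\label{lem_negative}
Let $\beta$ be a product of $N-2$ K\"ahler forms, and $\alpha$ a smooth real $(1,1)$-form on $X'$. Let $K$ be either

\smallskip
$(1)$ a smooth connected hypersurface with $\int_K\alpha\wedge\beta<0$, or

\smallskip
$(2)$ a closed algebraic subset of codimension at least two.

\smallskip\noindent
Then $(\alpha+dd^ch)\wedge\beta$ is negative definite along $K$ for some $h\in C^\infty(X')$.
\end{lemma}

\begin{proof}
Let $u=\sum\|s_a\|^2$, where the $s_a$ are sections of a Hermitian line bundle that generate the ideal of $K$. At a point of $K$, the form $dd^cu$ is a positive multiple of $\sum i\,ds_a\wedge d\bar s_a$. So $dd^cu\wedge\beta$ is semipositive there, and it vanishes on a covector $\xi$ exactly when $\xi\wedge ds_a=0$ for all $a$.

(1) On $K$, the operator $h\mapsto dd^ch\wedge\beta$ is elliptic and self-adjoint, and its kernel consists of the constants. Hence there is a smooth function $h_0$, which we extend to $X'$, such that $(\alpha+dd^ch_0)\wedge\beta$ restricts to a negative volume form on $K$. This says that the associated Hermitian form is negative on the conormal line of $K$. That line is the kernel of $dd^cu\wedge\beta$. By compactness, $h=h_0-Cu$ works for large $C$.

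(2) By induction on $\dim K$, there is a function $h_0$ that works along the singular locus of $K$, hence on a neighbourhood of it. At smooth points of $K$ the $ds_a$ span a space of dimension at least two, so $dd^cu\wedge\beta$ is positive definite there. Again $h=h_0-Cu$ works for large $C$.
\end{proof}

We now apply Lemma \ref{lem_flux} to $(W_m,E,\ts)$.

\begin{lemma}\label{lem_compare}
For $i\in\{0,1,2\}$ and $\eps>0$ there is a constant $C$ such that, for all $r$,
\[
\|\ts\|_{\{\lambda_{H_i+\eps E}<r\}}\leq C\,M_{(1-i)m}(r+C)+C.
\]
\end{lemma}

\begin{proof}
We may assume that $\eta$ is the curvature form of an ample divisor $A$ on $W$. Let $W\to W'\to X$ be the Stein factorization of $\pi_i$. Since $\pi_i$ is \'etale on $V$, the first map is an isomorphism over the image of $V$. Also $H_i$ is the pull-back of an ample divisor on $W'$. Applying Serre's theorem to the direct image of $\mathcal O(-A)$ on $W'$, we find $k\geq1$ such that $kH_i-A$ has sections $s_a$ with no common zero in $V$.

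Put $\rho=-\frac12\log\sum\|s_a\|^2$, for a metric with curvature $k\omega_i-\eta$. After scaling the sections, we have on $V$
\[
dd^c\rho\leq k\omega_i-\eta,\qquad0\leq\rho\leq C\lambda_E+C,
\]
the last bound by the Nullstellensatz. For small $t>0$, the exhaustion $\psi=\tau_i+t\rho+t^2\lambda_E$ of $V$ therefore satisfies
\[
dd^c\psi\leq(1+kt)\omega_i-\tfrac t2\eta,\qquad\tau_i\leq\psi\leq\lambda_{H_i+\eps E}+C.
\]
By Lemma \ref{lem_flux}(1), for $0\leq a\leq N-2$,
\[
\int_{\{\psi<r\}}\ts\wedge\eta^{a+1}\wedge\omega_i^{N-2-a}\leq C\int_{\{\psi<r\}}\ts\wedge\eta^a\wedge\omega_i^{N-1-a}.
\]
Combine these inequalities and use (\ref{eq_change}).
\end{proof}

\subsection{Limits at the boundary}
The following construction is a variant of the Ahlfors--Nevanlinna currents of an entire curve (cf.\ \cite{Mc98}). Let $\lambda=(\lambda_j)_j$; it takes values in a closed orthant $Q$.

\begin{lemma}\label{lem_limit}
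Let $r_n\to\infty$ and $c_n\to\infty$, and suppose that $\|S'\|_{\{\lambda_F<tr_n\}}=O(c_n)$ for every $t>0$. After passing to a subsequence, there are positive Radon measures $\nu_j$ on $[0,\infty)$ such that
\[
c_n^{-1}\chi(\lambda/r_n)\,S'\longrightarrow\sum_j\Big(\int\chi(s\mathbf e_j)\,d\nu_j(s)\Big)[F_j]
\]
weakly on $X'$, for every continuous function $\chi$ on $Q$ with compact support. Here $(\mathbf e_j)$ is the standard basis.
\end{lemma}

\begin{proof}
The currents on the left have bounded mass. By a diagonal argument we may assume that they converge for every $\chi$. The limit $S_\chi$ is linear in $\chi$ and positive for $\chi\geq0$. It is supported on $F$, because $c_n\to\infty$.

We claim that $S_\chi$ is closed. We may assume that $N\geq2$ and that $\chi$ is smooth. Let $\psi$ be $\lambda_F$ or $\lambda_F+\lambda_j$. Apply (\ref{eq_stokes}) to the function $\chi_0(\cdot/r_n)$, where $\chi_0'\leq-1$ on $[0,2t]$. Since $dd^c\psi$ is smooth on $X'$, we get
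\[
\int_{\{\lambda_F<tr_n\}}S'\wedge\eta^{N-2}\wedge d\psi\wedge d^c\psi=O(r_nc_n).
\]
By the triangle inequality the same bound holds with $\lambda_j$ in place of $\psi$. By the Cauchy--Schwarz inequality, $d\lambda_j\wedge S'$ has mass $O(r_n^{1/2}c_n)$ on $\{\lambda_F<tr_n\}$. Hence the differential of $c_n^{-1}\chi(\lambda/r_n)S'$ has mass $O(r_n^{-1/2})$, which proves the claim.

By the support theorem, $S_\chi=\sum_j\nu_j(\chi)[F_j]$, and each $\nu_j$ is a positive Radon measure on $Q$. Near a general point of $F_j$, the functions $\lambda_i$ with $i\neq j$ are bounded. So $\nu_j(\chi)=0$ whenever the support of $\chi$ misses the $j$-th axis, that is, $\nu_j$ is carried by this axis.
\end{proof}

\section{Proofs of the main theorems}\label{sec_proof}

\subsection{Growth of currents}
All the main theorems follow from the next statement.

\begin{theorem}\label{thm_growth}
Let $f$ be $p$-cohomologically hyperbolic, $S$ a closed positive $(1,1)$-current on $U$, and $\kappa>0$. Assume that for each sufficiently large $m$, as $r\to\infty$,
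\begin{equation}\label{eq_hyp}
\begin{aligned}
T_m(r)&\leq\mu_p^{\kappa m}\,T(2r)+O(r),\\
T_{-m}(r)&\leq\mu_{p+1}^{-\kappa m}\,T(2r)+O(r)\qquad(\text{if }p<N).
\end{aligned}
\end{equation}
Then either $S$ has finite mass, or $T(r)=O(r^{\kappa'})$ for every $\kappa'>\kappa$. In particular, $S$ has finite mass if $\kappa<1$.
\end{theorem}

The constants in $O(r)$ may depend on $m$. For the rest of this subsection we assume that $S$ has infinite mass, that is, $M(r)\to\infty$. We first rule out fast growth, and then prove a precise inequality for the currents that remain.

\begin{proposition}\label{prop_doubling}
If \eqref{eq_hyp} holds for all large $m$, then $M(2r)=O(M(r))$.
\end{proposition}

\begin{proof}
Fix $m$ so large that (\ref{eq_hyp}) holds and
\begin{equation}\label{eq_m}
5\gamma_m(\mu_p^{-m}+\mu_{p+1}^m)(D^N)<\tfrac14.
\end{equation}
Let $\mathcal A$ be the set of effective $\RR$-divisors $Z=\sum z_jE_j$ on $W_m$ such that
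\begin{equation}\label{eq_adm}
\|\ts\|_{\{\lambda_{Z+\eps E}<r\}}=O(M(r))\quad\text{for every }\eps>0.
\end{equation}
This set is closed. We have $Z+\eps E\geq(1+\eps')(Z+\frac\eps2E)$ for some $\eps'>0$. So if $Z\in\mathcal A$, then (\ref{eq_adm}) remains true with $r+C$ in place of $r$ on the left, for any constant $C$.

\smallskip
\emph{Step 1: an element of $\mathcal A$.} By (\ref{eq_MT}) and (\ref{eq_hyp}), we have $M_m(r)=O(M(4r))$. Lemma \ref{lem_compare} then gives $5H_0\in\mathcal A$. If $p=N$, put $Z_0=5H_0$. If $p<N$, then likewise $5H_2\in\mathcal A$, and (\ref{eq_min}) shows that $Z_0:=5\min(H_0,H_2)$ lies in $\mathcal A$. Among the elements $Z\leq Z_0$ of $\mathcal A$, choose one for which $\sum z_j$ is minimal.

\smallskip
\emph{Step 2: $Z$ is weakly nef.} Suppose that $(Z\cdot E_j\cdot\beta)<0$, where $\beta$ is a product of ample divisors. We represent $\beta$ by a product of K\"ahler forms. We have $z_j>0$, so we can fix $t\in(0,z_j)$ such that $Z'=Z-tE_j+\eps E$ satisfies $(Z'\cdot E_j\cdot\beta)<0$ for all small $\eps>0$.

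By Lemma \ref{lem_negative}(1), there is $h\in C^\infty(W)$ such that, for the exhaustion $\psi=\lambda_{Z'}+h$, the form $dd^c\psi\wedge\beta$ is negative definite along $E_j$. Let $\mathcal U\supset E_j$ be given by Lemma \ref{lem_flux}(2). Since $\lambda_j$ is bounded outside $\mathcal U$, there are constants $C,C'$ with
\[
\|\ts\|_{\{\lambda_{Z'}<r\}}\leq C\|\ts\|_{\{\psi<r+C\}\setminus\mathcal U}\leq C\|\ts\|_{\{\lambda_{Z+\eps E}<r+C'\}}=O(M(r)).
\]
Thus $Z-tE_j\in\mathcal A$, contradicting minimality.

\smallskip
\emph{Step 3: return to $X$.} We have $b_0(Z)\leq5$, and $b_2(Z)\leq5$ if $p<N$. Proposition \ref{prop_three} and (\ref{eq_m}) give $(D^N)b_1(Z)<1/4$. Take $j(k)$ and $\Sigma$ from Lemma \ref{lem_select}, and choose $\eps>0$ with $z_j+\eps\leq h_{1j}/4$ for all $j=j(k)$.

On each polydisc $\Delta'$ of that lemma, shrunk if necessary, we have $\lambda_{Z+\eps E}\leq\tau_1/4+O(1)$. Since $\Delta'\setminus E$ covers $\Delta\setminus D$, it follows that $\|S\|_{\Delta\cap\{\tau<3r\}}=O(M(r))$. By compactness, for every open set $\mathcal U\supset\Sigma$ in $X$,
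\[
\|S\|_{\{\tau<3r\}\setminus\mathcal U}=O(M(r)).
\]
Finally, apply Lemma \ref{lem_negative}(2) on $X$ with $K=\Sigma$, $\alpha=\omega$ and $\beta=\omega^{N-2}$, and then Lemma \ref{lem_flux}(2) with $\psi=\tau+h$. We obtain $\mathcal U\supset\Sigma$ and $C$ such that
\[
M(2r)\leq C\|S\|_{\{\tau<2r+C\}\setminus\mathcal U}=O(M(r)).\qedhere
\]
\end{proof}

The next inequality uses no invariance property of $S$.

\begin{proposition}\label{prop_recursion}
Suppose that $M(2r)=O(M(r))$. Fix $m\geq1$ and put
\[
t_0=4\gamma_m(D^N)\mu_p^{-m},\qquad t_2=4\gamma_m(D^N)\mu_{p+1}^m.
\]
Then, for all sufficiently large $r$,
\[
T(r)\leq2\max\{T_m(t_0r),\ T_{-m}(t_2r)\}.
\]
\end{proposition}

\begin{proof}
Suppose that the inequality fails along a sequence $r_n\to\infty$. Put $c_n=M(r_n)$. By the doubling assumption, Lemma \ref{lem_limit} applies to $(X,D,S)$. By Lemma \ref{lem_compare} with $i=1$, it also applies to $(W_m,E,\ts)$. Passing to a subsequence, we obtain measures $\sigma_k$ attached to the $D_k$ and measures $\nu_j$ attached to the $E_j$. In particular,
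\begin{equation}\label{eq_P}
P:=\lim_{n\to\infty}\frac{T(r_n)}{r_nc_n}=\sum_k(D_k\cdot D^{N-1})\int(1-s)^+d\sigma_k(s).
\end{equation}
We have $P>0$, because $T(r)\geq\frac r2M(r/2)$. Set $c=P/(2(D^N))$.

If $\nu_j=0$, put $z_j=0$. Otherwise let $z_j$ be the unique positive number with
\begin{equation}\label{eq_z}
\int(1-z_js)^+d\nu_j(s)=c\,z_j.
\end{equation}
It exists because the left side is continuous and non-increasing in $z_j>0$, and positive for small $z_j$. Thus (\ref{eq_z}) holds for all $j$. Let $Z=\sum z_jE_j$.

\smallskip
\emph{Step 1: $Z$ is weakly nef.} Suppose that $(Z\cdot E_a\cdot\beta)<0$, with $\beta$ a product of ample divisors, again represented by K\"ahler forms. The same inequality holds for $Z'=Z+\eps E=\sum z_j'E_j$ when $\eps>0$ is small. Let $\chi$ be smooth, convex, non-increasing, and zero on $[2,\infty)$. Put $\psi=\lambda_{Z'}/r_n$. Since $\lambda_a\geq0$ and $\chi''\geq0$, integration by parts gives
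\begin{align*}
\int\chi(\psi)\,dd^c\lambda_a\wedge\ts\wedge\beta
&=\int\lambda_a\,dd^c\chi(\psi)\wedge\ts\wedge\beta\\
&\geq\int\frac{\lambda_a}{r_n}\,\chi'(\psi)\,dd^c\lambda_{Z'}\wedge\ts\wedge\beta.
\end{align*}
Divide by $c_n$ and let $n\to\infty$. The $a$-th coordinate vanishes on all the other axes, so we get
\[
\sum_j(E_j\cdot E_a\cdot\beta)\int\chi(z_j's)\,d\nu_j(s)\geq(Z'\cdot E_a\cdot\beta)\int s\,\chi'(z_a's)\,d\nu_a(s)\geq0.
\]
Let $\chi$ tend uniformly to $(1-\cdot)^+$, and then let $\eps\to0$. By (\ref{eq_z}), the left side tends to $c\,(Z\cdot E_a\cdot\beta)$, which is negative. This is a contradiction.

\smallskip
\emph{Step 2: the degrees at times $0$ and $2m$.} Let $i=0$, or let $i=2$ and $p<N$. For every $j$ we have
\begin{equation}\label{eq_tz}
t_iz_j\leq h_{ij}+\frac1c\int(t_i-h_{ij}s)^+d\nu_j(s).
\end{equation}
Indeed, this is clear if $t_iz_j\leq h_{ij}$. Otherwise $(t_i-h_{ij}s)^+\geq t_i(1-z_js)^+$, and we use (\ref{eq_z}).

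Apply Lemma \ref{lem_limit} to the function $(t_i-\sum_jh_{ij}x_j)^+$ on $Q$, multiplied by cut-off functions increasing to $1$, and pair with $\omega_i^{N-1}$. Using $\tau_i=\lambda_{H_i}+O(1)$ and (\ref{eq_change}), we find
\[
\sum_j(E_j\cdot H_i^{N-1})\int(t_i-h_{ij}s)^+d\nu_j(s)\leq\deg(\pi_i)\liminf_{n\to\infty}\frac{T_{(1-i)m}(t_ir_n)}{r_nc_n},
\]
where terms with $(E_j\cdot H_i^{N-1})=0$ are omitted. By the choice of $r_n$, the right side is at most $\deg(\pi_i)P/2=c\,(H_i^N)$. Multiplying (\ref{eq_tz}) by $(E_j\cdot H_i^{N-1})$ and summing, we conclude that $t_i\,b_i(Z)\leq2$.

\smallskip
\emph{Step 3: the degree at time $m$.} Proposition \ref{prop_three} now gives $(D^N)b_1(Z)\leq1$. So for each $k$, the index $j=j(k)$ of Lemma \ref{lem_select} satisfies $z_j\leq h_{1j}$. The map $\Delta'\to\Delta$ of that lemma pushes $(1-\tau_1/r_n)^+\ts$ forward to $h_{1j}(1-\tau/r_n)^+S$, and it pushes $[E_j]$ forward to $[D_k]$. Dividing by $c_n$ and passing to the limit, we obtain
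\begin{align*}
h_{1j}\int(1-s)^+d\sigma_k(s)&=\int(1-h_{1j}s)^+d\nu_j(s)\\
&\leq\int(1-z_js)^+d\nu_j(s)=c\,z_j\leq c\,h_{1j}.
\end{align*}
Then (\ref{eq_P}) gives $P\leq c\,(D^N)=P/2$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_growth}]
Assume that $S$ has infinite mass, so that $r=o(T(r))$. Fix $\kappa'>\kappa$. Throughout the proof, the terms containing $t_2$ are omitted if $p=N$. Since $\gamma_m^{1/m}\to1$, we can fix a large $m$ for which (\ref{eq_hyp}) holds and
\[
3\mu_p^{\kappa m}(2t_0)^{\kappa'}\leq1,\qquad3\mu_{p+1}^{-\kappa m}(2t_2)^{\kappa'}\leq1.
\]
In particular $2t_0,2t_2<1$. By Propositions \ref{prop_doubling} and \ref{prop_recursion} and by (\ref{eq_hyp}), for all large $r$,
\[
T(r)\leq3\max\{\mu_p^{\kappa m}\,T(2t_0r),\ \mu_{p+1}^{-\kappa m}\,T(2t_2r)\}.
\]
Hence the continuous function $G(r)=T(r)/r^{\kappa'}$ satisfies
\[
G(r)\leq\max\{G(2t_0r),G(2t_2r)\}
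\]
for all large $r$. Iterating, we see that $G(r)$ is at most the maximum of $G$ on a fixed compact subinterval of $(0,\infty)$. So $T(r)=O(r^{\kappa'})$. If $\kappa<1$ we may take $\kappa'=1$, which contradicts $r=o(T(r))$.
\end{proof}

\subsection{Algebraicity of invariant objects}

\begin{proof}[Proof of Theorem \ref{thm_current}]
From $(f^m)^*S=\theta^mS$ and a change of variables, we get $T_{\pm m}(r)=\theta^{\pm m}T(r)+O(r)$. Choose $\kappa\in(0,1)$ with $\mu_{p+1}^\kappa\leq\theta\leq\mu_p^\kappa$. Then (\ref{eq_hyp}) holds, so $S$ has finite mass by Theorem \ref{thm_growth}. It extends to $X$ by the Skoda--El Mir theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_linear}]
In case (1) replace $\Phi$ by $[1:\Phi]$, and in case (2) use the Pl\"ucker embedding. We are reduced to a meromorphic map $\Phi$ to a projective space with $\Phi\circ f=[A\Phi]$, where $A$ is an invertible matrix over $\CC(X)$. Put $A_m=(A\circ f^{m-1})\cdots(A\circ f)A$. Then
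\[
\Phi\circ f^m=[A_m\Phi],\qquad\Phi=[A_m^{-1}(\Phi\circ f^m)].
\]
By Lemma \ref{lem_fmt} with $l=e=1$, the current $S_\Phi$ satisfies (\ref{eq_hyp}) with $\kappa=1/2$. It has finite mass by Theorem \ref{thm_growth}, so $\Phi$ is rational by Lemma \ref{lem_fmt}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_geom}]
(1) By Theorem \ref{thm_linear}(1), $h$ is rational. Then $e^h$ is a holomorphic first integral on a non-empty Zariski open subset, so it is rational too. This forces $h$ to be constant.

(2) We have $f^*[\Gamma]=[\Gamma]$ on a Zariski open subset where $f$ is \'etale. By Theorem \ref{thm_current}, $\Gamma$ has finite volume. Its closure in $X$ is analytic by \cite{Bi64}, hence algebraic.

(3) After shrinking $U$, trivialize its tangent bundle by regular vector fields. The differential of $f$ becomes a matrix $A\in\mathrm{GL}_N(\CC(X))$. An invariant distribution becomes a meromorphic map $\Phi$ to a Grassmannian with $\Phi\circ f=A\Phi$, and Theorem \ref{thm_linear}(2) applies.
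\end{proof}

\subsection{Examples}

\begin{example}
Let $Q\colon\CC^n\to\CC^n$ be a polynomial map of degree $q\geq2$ whose homogeneous part of degree $q$ vanishes only at the origin. The coupled H\'enon map
\[
f(x,y)=(Q(x)-y,\ x)
\]
is a regular automorphism of $\CC^{2n}$, and it is symplectic when $Q$ is a gradient. Its dynamical degrees are $\delta_k=q^{\min(k,2n-k)}$ (cf.\ \cite{Si99}). Whatever the lower order terms of $Q$ are, $f$ has no non-constant meromorphic first integral, and all its invariant holomorphic foliations are algebraic.
\end{example}

\begin{example}\label{ex_mon}
Let $f$ be the monomial self-map of $U=(\CC^*)^N$ given by an integer matrix $A$ with $\det A\neq0$. The numbers $\mu_k$ are the moduli of the eigenvalues of $A$ \cite{FW12,Li12}. Let $\ell\neq0$ be a complex linear form with $\ell\circ A=\zeta\ell$, and let $a>1$. The current
\[
S=dd^c\,\big|\ell(\log|z_1|,\dots,\log|z_N|)\big|^a
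\]
is closed and positive, and $f^*S=|\zeta|^aS$. It has infinite mass, because the convex function $|\ell|^a$ has unbounded slope.

So for hyperbolic monomial maps, the conclusion of Theorem \ref{thm_current} fails for every $\theta>\mu_p$ and every $\theta\in(0,\mu_{p+1})$. For a monomial map that is not cohomologically hyperbolic we can take $|\zeta|=1$, and it fails for $\theta=1$.
\end{example}

\section{Meromorphic semiconjugacies}\label{sec_semi}

\begin{proof}[Proof of Theorem \ref{thm_semi}]
We may assume that $n=\dim Y\geq1$. The function $T_\Phi$ is defined using a fixed embedding $Y\subset\PP^k$; let $L$ be the hyperplane class. Resolve $g^m$ by morphisms $q_0,q_1\colon Y'\to Y$, with $q_0$ birational and $q_1=g^m\circ q_0$. Let $e_m$ be the least integer greater than $n\deg_1(g^m)/(L^n)$. Then $e_m^{1/m}\to\delta_1(g)$.

By Siu's inequality \cite[Theorem 2.2.15]{La04}, a difference $A-B$ of nef divisors is big if $(A^n)>n(A^{n-1}\cdot B)$. Hence $e_mq_0^*L-q_1^*L$ is big. Take $l$ so large that $l(e_mq_0^*L-q_1^*L)$ has a section $s\neq0$, and that every section of $le_mL$ on $Y$ is the restriction of a polynomial. Multiplying the components of $v_l\circ q_1$ by $s$, we see that $v_l\circ g^m$ is given by polynomials of degree $le_m$. They do not all vanish on the image of $\Phi$, which is Zariski dense. So Lemma \ref{lem_fmt}(1) gives
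\[
T_m(r)\leq e_mT(2r)+O(r).
\]
If $p<N$, the same argument applies to $\Phi=g^{-m}\circ\Phi\circ f^m$. By Lemma \ref{lem_fmt}(2), we have $T_{-m}(r)\leq e_{-m}T(2r)+O(r)$, with $e_{-m}^{1/m}\to\delta_1(g^{-1})$.

Thus (\ref{eq_hyp}) holds for large $m$, with $\kappa+\eps/2$ in place of $\kappa$. We conclude by Theorem \ref{thm_growth} and Lemma \ref{lem_fmt}(3).
\end{proof}

\begin{example}\label{ex_tate}
Let $f(z)=z^2$ on $U=\CC^*$, and let $\Phi\colon\CC^*\to Y=\CC^*/q^{\ZZ}$ be the quotient map, where $0<|q|<1$. It semiconjugates $f$ to the doubling map $g$ of the elliptic curve $Y$. Here $\kappa=\log4/\log2=2$. The form $S_\Phi$ is comparable to $i\,dz\wedge d\bar z/|z|^2$, so $T_\Phi(r)$ is comparable to $r^2$. Hence the exponent in Theorem \ref{thm_semi} cannot be lowered.
\end{example}

\begin{example}
Transcendental solutions also occur for invertible maps. Let $\Lambda=\ZZ[i]^2$, and put
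\[
G=(\Lambda\otimes_\ZZ\CC)/\Lambda\cong(\CC^*)^4,\qquad Y=\CC^2/\Lambda.
\]
A matrix in $\mathrm{SL}_2(\ZZ)$ with an eigenvalue $a>1$ induces automorphisms $f$ of $G$ and $g$ of $Y$. The natural linear map $\Lambda\otimes_\ZZ\CC\to\CC^2$ induces a surjective holomorphic homomorphism $\Phi\colon G\to Y$ with $\Phi\circ f=g\circ\Phi$. It is not rational, since $G$ is a rational variety.

The numbers $\mu_k$ of $f\times g$ are $a^2,a,a,a^{-1},a^{-1},a^{-2}$, so $f\times g$ is cohomologically hyperbolic. It commutes with the transcendental biholomorphism $(z,y)\mapsto(z,y+\Phi(z))$ of $G\times Y$. Thus the algebraicity of holomorphic conjugacies proved in \cite{CD24a} for $\CC^2$ does not extend to all quasi-projective manifolds.
\end{example}

\end{document}
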